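\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,longtable}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
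\numberwithin{equation}{section}

\title[Linear relations among partition functions of lattice VOAs]{On linear relations among partition functions of lattice vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article, we determine, up to a power of a logarithm, the least genus in which the partition functions of the holomorphic lattice vertex operator algebras of central charge $m$ are linearly independent.
For large $m$, it lies between $m^2/81$ and a constant multiple of $m^2(\log m)^4$.
As an application, we show that the least weight of a non-zero Siegel modular form of level one vanishing on all Jacobians of genus $g$ is $g^{1/2+o(1)}$.
\end{abstract}
\maketitle

\section{Introduction}
In this article, we ask how large the genus must be for the partition functions of the holomorphic lattice vertex operator algebras (VOAs) of a given central charge to be linearly independent.
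Let $L$ be an even unimodular lattice of rank $m$.
Up to a factor independent of $L$, the partition function of the lattice VOA $V_L$ on a Riemann surface of genus $g$ is the value of the Siegel theta series $\Theta_L^{(g)}$ at the period matrix.
A linear relation among partition functions therefore gives a Siegel modular form of weight $m/2$ that vanishes on the Jacobian locus $\cJ_g$.
We denote by $\gamma(m)$ the least genus in which there is no non-trivial relation.

For $m=16$, the difference of the two theta series is a multiple of Schottky's equation in genus $4$ (\cite{Ig}), and Grushevsky and Salvati Manni \cite{GS} proved that it does not vanish on $\cJ_5$.
Thus $\gamma(16)=5$.
Codogni and Shepherd-Barron \cite{CS} proved that no relation holds in all genera, that is, $\gamma(m)$ is finite.
Higher genus partition functions of general holomorphic VOAs are studied in \cite{GV,CC}.
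If $\cJ_g$ is replaced by the whole Siegel upper half space, then the corresponding threshold lies between $m/2$ and $3m/4$ for $m\ge24$, by a recent result of M\"uller \cite{Mu}.
To our knowledge, the growth of $\gamma(m)$ itself has not been determined.

It turns out that relations survive much longer on $\cJ_g$.
We will see this by counting.
There are at least $\exp((\frac14+o(1))m^2\log m)$ lattices, while the Hurwitz space shows that the modular forms of weight $k$ restrict to a space of dimension $\exp(O(g\log gk))$ on $\cJ_g$.

The harder task is to show that the relations disappear at almost the same point.
Given a relation, we want to choose one lattice $L_0$ occurring in it, and to read off from the partition function of $V_L$ the number of tuples in $L$ having the Gram matrix of a generating set of $L_0$.
A handle carrying states of weight one acts by currents.
This was used in \cite{GV} to extract Casimir operators, and it is the counterpart of the comparison in \cite{CS} between vanishing in genus $g+1$ and multiplicity in genus $g$.
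When $L$ has roots, the currents do not single out a Cartan subalgebra, and we need a quantitative form of the first fundamental theorem of invariant theory for $(V_L)_1$.
It allows us to insert a polynomial of degree $D$ in the Gram matrix with $O(D+m^2\log m)$ handles.

The polynomials that we need have degree about $m^{5/2}$, so this is not enough.
A single handle of weight $t$ contributes a factor of degree $t$, together with unwanted terms coming from the lattice vectors of norm at most $2t$.
We will fix the Gram matrix in stages, beginning with the shortest generators.
By an extremal choice of $L_0$, at each stage all these vectors lie in a sublattice that has already been fixed, and the unwanted terms can then be removed by induction on the degree.

We now state the main theorem.

\begin{theorem}\label{T:main}
There is an absolute constant $C$ such that
$$\frac{m^2}{81}<\gamma(m)\le Cm^2(\log m)^4$$
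for all sufficiently large $m$ divisible by $8$.
In particular, $\gamma(m)=m^{2+o(1)}$.
\end{theorem}

For $g\ge4$, let $w(g)$ be the least weight of a non-zero Siegel modular form for $\mathrm{Sp}_{2g}(\Z)$ that vanishes on $\cJ_g$.

\begin{corollary}\label{C:main}
There is an absolute constant $C$ such that, for all sufficiently large $g$,
$$\frac{\sqrt g}{C(\log g)^2}\le w(g)\le 5\sqrt g.$$
\end{corollary}

Unlike the equations for $\cJ_g$ in terms of theta constants (cf.\ \cite{vG,FGS}), the forms in Corollary \ref{C:main} are not explicit, and we do not claim that they cut out $\cJ_g$.
We also do not know whether the logarithmic factors can be removed (see Remark \ref{R:log}).

\medskip

The article is arranged as follows.
In Section 2, we recall the facts on lattices, theta series and partition functions that will be used.
In Section 3, we prove an interpolation lemma for lattice points in a ball and make the extremal choice of $L_0$.
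In Section 4, we express the invariant tensors of $(V_L)_1$ by diagrams of controlled size.
In Section 5, we extract sums over lattice vectors from the partition functions.
In Section 6, we bound the number of independent modular forms on $\cJ_g$.
In Section 7, we combine these results to prove Theorem \ref{T:main} and Corollary \ref{C:main}.

\begin{center}
{\bf Notations}
\begin{small}
\begin{longtable}{ll}
$C$& a positive absolute constant, which may change from line to line.\\
$(\cdot|\cdot)$, $|v|^2$& the bilinear form of a lattice, and the norm $(v|v)$.\\
$\langle\cdot|\cdot\rangle$& the invariant bilinear form on $V_L$.\\
$\cC_g$& the span of the contractions of genus $g$ (Definition \ref{D:con}).\\
$f_\Gamma(L,y)$& the matrix coefficient attached to a weighted graph $\Gamma$ (Section \ref{S:graph}).\\
$\HH_g$& the Siegel upper half space of degree $g$.\\
$\cJ_g$& the set of period matrices of compact Riemann surfaces of genus $g$.\\
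$\cL_m$& the set of isometry classes of even unimodular lattices of rank $m$.\\
$O(L)$& the group of isometries of $L$.\\
$O(\g)$& the group of automorphisms of a Lie algebra $\g$ that preserve its form.\\
$o(a)$& the zero mode $a_{(t-1)}$ of a vector $a$ of weight $t$.\\
\end{longtable}
\end{small}
\end{center}

\section{Preliminary}
In this section, we fix our conventions and state the known results that we need.
All lattices are positive-definite, and $m$ is a positive multiple of $8$.

\subsection{Even unimodular lattices}

\begin{lemma}\label{L:lat}
\begin{enumerate}[{\rm (1)}]
\item $\log|\cL_m|\ge\frac14m^2\log m-Cm^2$.
\item Every $L\in\cL_m$ is generated by vectors of norm at most $64m(\log m+10)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Minkowski--Siegel mass formula (\cite[Chapter V]{Se}),
$$|\cL_m|\ge\sum_{L\in\cL_m}\frac1{|O(L)|}=\frac{|B_{m/2}|}{m}\prod_{j=1}^{m/2-1}\frac{|B_{2j}|}{4j}.$$
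Since the Bernoulli numbers satisfy $\log|B_{2j}|=2j\log j+O(j)$, we obtain (1).

It is proved in \cite{RS} that a lattice of rank $m$ and determinant $1$, all of whose sublattices have determinant at least $1$, has covering radius at most $4\sqrt m(\log m+10)$.
This applies to $L$ because $L$ is integral.
The vectors defining the facets of the Voronoi cell generate $L$, and their length is at most twice the covering radius.
This proves (2).
\end{proof}

\subsection{Theta series and the Jacobian locus}
For $L\in\cL_m$ and $\tau\in\HH_g$, set
$$\Theta_L^{(g)}(\tau)=\sum_{y\in L^g}\exp\Big(\pi\sqrt{-1}\sum_{i,j}\tau_{ij}(y_i|y_j)\Big).$$
This belongs to the space $M_{m/2}(\mathrm{Sp}_{2g}(\Z))$ of Siegel modular forms of weight $m/2$.
If $g\ge m$, then these series are linearly independent on $\HH_g$, since the Gram matrix of a generating set of $L$ is represented by no other member of $\cL_m$.
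We will use the following theorem on singular modular forms.

\begin{theorem}[\cite{Fr}]\label{T:sing}
Let $0<k<g/2$.
Then $M_k(\mathrm{Sp}_{2g}(\Z))=0$ unless $4$ divides $k$, in which case it is spanned by the $\Theta_L^{(g)}$ with $L\in\cL_{2k}$.
\end{theorem}

\begin{definition}
A \emph{relation of genus $g$} is a family $(c_L)_{L\in\cL_m}$ of complex numbers such that $\sum_Lc_L\Theta_L^{(g)}$ vanishes on $\cJ_g$.
\end{definition}

A relation of genus $g+1$ is also a relation of genus $g$.
Indeed, for $\tau\in\cJ_g$ and $\tau'\in\HH_1$, the matrix $\mathrm{diag}(\tau,\tau')$ lies in the closure of $\cJ_{g+1}$, and we may let $\mathrm{Im}\,\tau'$ tend to infinity.
Hence a non-zero relation of genus $g$ exists if and only if $g<\gamma(m)$.

\subsection{Lattice VOAs and their partition functions}
Let $L\in\cL_m$ and $\h=\C\otimes_\Z L$.
We refer to \cite{FLM} for the lattice VOA
$$V=V_L=\bigoplus_{y\in L}M(1)\otimes e^y=\bigoplus_{n\ge0}V_n,\qquad Y(a,z)=\sum_{j\in\Z}a_{(j)}z^{-j-1},$$
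where $M(1)$ is the Heisenberg VOA of $\h$.
We say that the vectors in $M(1)\otimes e^y$ have \emph{momentum} $y$.
The momenta occurring in $V_n$ satisfy $|y|^2\le2n$, and if $|y|^2=2n$, then $\C e^y$ is the whole subspace of momentum $y$ in $V_n$.

We identify $V_0=\C\1$ with $\C$, and scale the invariant form so that $\langle a|b\rangle=a_{(1)}b$ on $V_1$.
It is non-degenerate on each $V_n$.
The notation $\sum_{a\in V_n}$ means a sum over a basis of $V_n$, and $a^*$ denotes the corresponding vector of the dual basis.

The space $V_1$ is a reductive Lie algebra with $[a,b]=a_{(0)}b$ and Cartan subalgebra $\h$.
Its simple ideals are of type $ADE$, and their roots are the vectors of norm $2$ in $L$.
For fixed $m$, the Lie algebra $V_1$ together with its form depends only on the root system of $L$.

For $n=(n_1,\dots,n_g)\in\Z_{\ge0}^g$, let $Z_L^n(z_1,\dots,z_{2g})$ be the rational function defined by the $V_0$-component of
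$$\sum_{a_1\in V_{n_1}}\cdots\sum_{a_g\in V_{n_g}}Y(a_1,z_1)Y(a_1^*,z_2)\cdots Y(a_g,z_{2g-1})Y(a_g^*,z_{2g})\1.$$
For distinct points $z_i$ and small non-zero $q_i$, let $\tau(z,q)\in\cJ_g$ be a period matrix of the surface obtained by attaching $g$ handles to $\PP^1$ with the sewing relations $(u-z_{2i-1})(u'-z_{2i})=q_i$.
Summing the charged partition functions of the Heisenberg VOA over the momenta gives the following well-known formula.

\begin{theorem}[\cite{Tu,TW}]\label{T:sew}
As power series in $q_1,\dots,q_g$,
$$\sum_{n}Z_L^n(z)\,q_1^{n_1}\cdots q_g^{n_g}=Z_M(z,q)^m\,\Theta_L^{(g)}(\tau(z,q)),$$
where $Z_M$ is the genus $g$ partition function of the Heisenberg VOA of rank one.
\end{theorem}

\begin{definition}\label{D:con}
Let $n\in\Z_{\ge0}^g$.
Let $E(v_1,\dots,v_{2g})$ be a formal expression built from the products $u_{(j)}v$, $j\in\Z$, in which each variable occurs once.
Assume that $E$ has weight $0$ when $v_{2i-1}$ and $v_{2i}$ have weight $n_i$.
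The function
$$\cL_m\to\C,\qquad L\mapsto\sum_{a_1\in V_{n_1}}\cdots\sum_{a_g\in V_{n_g}}E(a_1,a_1^*,\dots,a_g,a_g^*)$$
is called a \emph{contraction of genus $g$}, and the pair $(a_i,a_i^*)$ is called a \emph{handle of weight $n_i$}.
Let $\cC_g$ be the linear span of these functions.
\end{definition}

\begin{lemma}\label{L:con}
\begin{enumerate}[{\rm (1)}]
\item $\cC_g\,\cC_{g'}\subset\cC_{g+g'}$ and $\cC_g\subset\cC_{g+1}$.
\item If $(c_L)$ is a relation of genus $g$ and $\Psi\in\cC_g$, then $\sum_Lc_L\Psi(L)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The product of two contractions is defined by the expression $E_{(-1)}E'$, and the constant function $1$ belongs to $\cC_1$, by using a handle of weight $0$.
This proves (1).

By Theorem \ref{T:sew}, a relation of genus $g$ satisfies $\sum_Lc_LZ_L^n=0$ for every $n$.
By the Jacobi identity, a correlation function containing $Y(u_{(j)}v,z')$ is obtained from the one containing $Y(u,z)Y(v,z')$ by applying $\mathrm{Res}_{z=z'}(z-z')^j$.
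Hence each contraction is obtained from some $Z_L^n$ by an iterated residue that does not depend on $L$, and (2) follows.
\end{proof}

\section{Lattice points and generating sequences}
In this section, we construct polynomials that recognize part of a Gram matrix, and we choose the Gram matrix to be recognized.

\subsection{Interpolation in a ball}
The next lemma is proved by restricting successively to a flag, as in the construction of Okounkov bodies (cf.\ \cite{LM}).

\begin{lemma}\label{L:ball}
Let $b_1,\dots,b_p$ be a basis of a Euclidean space, and let $\Lambda$ be the lattice dual to $\sum_i\Z b_i$.
Set $B=\sum_i|b_i|^2$.
Then every function on the set of points of $\Lambda$ in a closed ball of radius $R$ is the restriction of a polynomial of degree at most $2R\sqrt B$.
\end{lemma}
\begin{proof}
Consider a non-zero exponential sum $f(z)=\sum_x\nu_xe^{(x|z)}$, where $x$ runs over the points of $\Lambda$ in the ball.
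By duality, it suffices to show that $f$ has multiplicity at most $2R\sqrt B$ at $z=0$.
We use induction on $p$, the case $p=0$ being trivial.

Let $u\in\Lambda$ satisfy $(u|b_i)=\delta_{i,p}$.
Then $u$ is primitive and $|u|\,|b_p|\ge1$.
In the group algebra of $\Lambda$, write $f=(e^{(u|z)}-1)^af_1$ with $a$ maximal.
The Newton polytope of a product is the sum of the Newton polytopes of the factors.
Hence, if $x$ is an exponent of $f_1$, then both $x$ and $x+au$ lie in the ball.
It follows that the exponents of $f_1$ project into a ball in $u^\perp$ of radius
$$R_1=\sqrt{R^2-a^2|u|^2/4}.$$
The projection of $\Lambda$ to $u^\perp$ is $\Lambda/\Z u$, which is dual to $\sum_{i<p}\Z b_i$.
By the maximality of $a$, the restriction of $f_1$ to $u^\perp$ is non-zero.
By induction, the multiplicity of $f$ is at most
$$a+2R_1\sqrt{B-|b_p|^2}\le 2\Big(\frac{a|u|}{2}\,|b_p|+R_1\sqrt{B-|b_p|^2}\Big)\le2R\sqrt B,$$
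where the last step is the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{L:ind}
Let $b_1,\dots,b_r$ be vectors of norm at most $2N$ in an integral lattice of rank $m$.
Let $0\le k\le r$, and assume that $b_1,\dots,b_k$ have norm at most $2t$.
Then there is a polynomial $P$ of degree at most $4r\sqrt{Nmt}$ in the variables $(y_i|y_{i'})$, $i<i'$, with the following property.
For vectors $y_1,\dots,y_r$ in any integral lattice such that $|y_i|=|b_i|$ for all $i$,
$$P(y)=\begin{cases}1&\text{if $(y_a|y_i)=(b_a|b_i)$ for all $a\le k$ and all $i$},\\ 0&\text{otherwise}.\end{cases}$$
\end{lemma}
\begin{proof}
Fix $i$.
Let $W_i$ be the real span of the $b_a$ with $a\le\min(k,i-1)$, and choose a basis $\{b_a\mid a\in A_i\}$ of $W_i$ from among these vectors.
We apply Lemma \ref{L:ball} to this basis and to the ball of radius $\sqrt{2N}$ about $0$; here $B\le2mt$.
We obtain a polynomial $P_i$ of degree at most $4\sqrt{Nmt}$ that equals $1$ at the projection of $b_i$ and $0$ at the other points of the dual lattice in the ball.
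Write $P_i$ in the coordinates $(b_a|\,\cdot\,)$, $a\in A_i$, substitute $(y_a|y_i)$ for them, and set $P=\prod_iP_i$.

If all the stated equalities hold, then $P(y)=1$.
Otherwise, let $i$ be the least index such that $(y_a|y_i)\ne(b_a|b_i)$ for some $a\le\min(k,i-1)$.
Then $y_a\mapsto b_a$ defines an isometry from the span of the $y_a$ with $a\le\min(k,i-1)$ onto $W_i$.
It sends the projection of $y_i$ to a point of the dual lattice in the ball, different from the projection of $b_i$.
Hence $P_i(y)=0$.
\end{proof}

\subsection{An extremal generating sequence}

\begin{lemma}\label{L:ext}
Let $S$ be a non-empty subset of $\cL_m$.
Then there are $L_0\in S$ and generators $b_1,\dots,b_r$ of $L_0$, of positive norms $2n_1\le\dots\le2n_r$, such that the following hold:
\begin{enumerate}[{\rm (1)}]
\item $n_r\le Cm(\log m)^2$ and $r\le Cm\log m$;
\item if $0\le k<r$, $L\in S$, and $y_1,\dots,y_k\in L$ have the same Gram matrix as $b_1,\dots,b_k$, then every vector of $L$ of norm less than $2n_{k+1}$ lies in $\sum_{i\le k}\Z y_i$.
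\end{enumerate}
\end{lemma}
\begin{proof}
Call a sequence of vectors \emph{strict} if no term lies in the $\Z$-span of the preceding terms.
This property depends only on the Gram matrix.
We define $n_1,n_2,\dots$ successively: $n_{k+1}$ is the least integer such that some lattice in $S$ contains a strict sequence with norms $2n_1,\dots,2n_{k+1}$.
We stop when there is no such integer.
Deleting a term of a strict sequence leaves a strict sequence, so $n_k\le n_{k+1}$.
By Lemma \ref{L:lat} (2), all $n_k$ are at most $N_0=32m(\log m+10)^2$.

Consider the covolume of the lattice generated by the first $k$ terms of such a sequence.
It is at least $1$.
A new term that raises the rank multiplies it by at most $\sqrt{2N_0}$, and any other new term divides it by at least $2$.
Hence the process stops at some $r\le m+\frac m2\log_2(2N_0)$, which gives (1).

Take a strict sequence $b_1,\dots,b_r$ with these norms in some $L_0\in S$.
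It generates $L_0$ because it cannot be extended.
In (2), a vector outside $\sum_{i\le k}\Z y_i$ extends the strict sequence $y_1,\dots,y_k$, so its norm is at least $2n_{k+1}$.
\end{proof}

\section{Invariant tensors of the weight one Lie algebra}
In this section, $\g=\z\oplus\bigoplus_i\s_i$ is a reductive Lie algebra of rank $m$ with center $\z$ and simple ideals $\s_i$ of type $ADE$.
It carries a non-degenerate invariant form $\langle\cdot|\cdot\rangle$ for which the roots have norm $2$.
We identify $\g$ with its dual, and write $\kappa_\g=\sum_ae_a\otimes e^a$ for the Casimir tensor, where $\{e_a\}$ and $\{e^a\}$ are dual bases.

A \emph{diagram with $d$ legs} is a graph with $d$ numbered vertices of valency one, whose other vertices are trivalent and cyclically oriented (cf.\ \cite{BN}).
Its \emph{size} is the number of edges.
Its \emph{value} in $\g^{\otimes d}$ is obtained by placing $\kappa_\g$ on each edge and contracting with $\langle[x,y]|z\rangle$ at each trivalent vertex.
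If a diagram is connected and has a trivalent vertex, then its value on $\g$ is the sum of its values on the $\s_i$.

\subsection{Simple Lie algebras}
We will use the following form of Tannaka duality.

\begin{theorem}[\cite{Sc}]\label{T:Sch}
Let $X$ be a Euclidean space.
Let $A$ be a graded subalgebra of the tensor algebra of $X$ that contains the metric tensor and is closed under contractions and permutations of factors.
Then $A$ is the algebra of all tensors invariant under the pointwise stabilizer of $A$ in $O(X)$.
\end{theorem}

Applying this to a compact real form of a simple Lie algebra $\s$, we see that the values of diagrams span the $\Aut\s$-invariant tensors.
We need a bound for their size that is uniform in $\s$.

\begin{lemma}\label{L:simple}
Let $\s$ be a simple Lie algebra of type $ADE$ and let $d\ge1$.
Then $(\s^{\otimes d})^{\Aut\s}$ is spanned by the values of diagrams of size at most $Cd$.
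\end{lemma}
\begin{proof}
First, we fix $\s$.
By Weyl's polarization theorem and the finite generation of invariants (\cite{We}), the multilinear invariants are spanned by products of multilinear invariants of bounded degree.
By Theorem \ref{T:Sch}, the assertion holds with a constant depending on $\s$.
It therefore suffices to treat $\mathfrak{sl}_n$ and $\mathfrak{so}_n$ ($n$ even) for all sufficiently large $n$.
Here $\Aut\mathfrak{so}_n$ is the image of $O_n$, and $\Aut\mathfrak{sl}_n$ is generated by the inner automorphisms and $\theta:x\mapsto-x^T$.

The invariants of $O_n$ and of $SL_n$ are spanned by products of traces $\tr(x_{i_1}\cdots x_{i_k})$ with $k\ge2$.
In degree $d\le n$, these products are linearly independent, apart from cyclic symmetry and, for $\mathfrak{so}_n$, reversal of a word (\cite{Pr,We}).
The value of a fixed diagram is a combination of such products whose coefficients are Laurent polynomials in $n$.
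The action of $\theta$ on the products does not depend on $n$.
For each $d\le6$, choose diagrams whose values form a basis of the invariants when $n=10$.
The determinant of their coefficients is then a non-zero Laurent polynomial in $n$.
Hence, for all large $n$, the invariants of degree at most $6$ are spanned by diagrams of bounded size.

Let $\s=\mathfrak{sl}_n$.
Define $\delta$ and the product $\circ$ on $\s$ by $\delta(x,y,z)=\tr((xy+yx)z)=\langle x\circ y|z\rangle$.
Then
$$xy=\frac12[x,y]+\frac12\,x\circ y+\frac{\langle x|y\rangle}{n}I.$$
Thus a product of traces of total degree $d$ is a combination of tensors obtained by contracting at most $d$ copies of the bracket and of $\delta$, and multiplying by copies of the form.
Since $\theta$ changes the sign of $\delta$, averaging over $\theta$ leaves the terms containing an even number of copies of $\delta$.
As $\delta\otimes\delta$ is an invariant of degree $6$, the assertion follows.

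Let $\s=\mathfrak{so}_n$, so that $\langle x|y\rangle=\frac12\tr(xy)$.
For a matrix $X$, we have $\sum_a\tr(Xe_a)e^a=X-X^T$ and $\sum_ae_aXe^a=\tr(X)I-X^T$.
Consequently,
$$\sum_{a,b}\tr(Xe_ae_b)\tr(e^be^aX')=(n-2)\tr(XX')+\tr(X)\tr(X').$$
Take words $X$ and $X'$ of lengths $k-3$ and $3$, where $k>6$.
This identity expresses a trace of length $k$ by a contraction of traces of lengths $k-1$ and $5$, and a product of traces of lengths $k-3$ and $3$.
By induction, a trace of length $k$ is a combination of diagrams of size at most $Ck$.
\end{proof}

Set $\Omega=\sum_a\ad e_a\otimes\ad e^a$.
For $k\ge1$, the operator $\Omega^k$ is the value of a connected diagram, namely a ladder.
For a simple Lie algebra $\s$ of type $ADE$, the module $\s\otimes\s$ has at most $7$ irreducible summands, so $\Omega$ has at most $7$ eigenvalues.
The least eigenvalue is $-2h$, where $h$ is the Coxeter number, and its eigenspace is $\C\kappa_\s$.

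\begin{lemma}\label{L:conn}
The diagrams in Lemma \ref{L:simple} can be taken to be connected.
\end{lemma}
\begin{proof}
Regarded as an operator on $\s\otimes\s$, the tensor $\kappa_\s\otimes\kappa_\s$ is a multiple of the projection onto $\C\kappa_\s$.
It is therefore a polynomial in $\Omega$ of degree at most $7$ without constant term.
Substituting this polynomial for two edges in different components joins the two components and increases the size by a bounded amount.
We need at most $Cd$ such substitutions.
\end{proof}

\subsection{Reductive Lie algebras}

\begin{lemma}\label{L:proj}
Let $\s$ be a simple Lie algebra of type $ADE$ and rank at most $m$.
There is a linear combination $\pi_\s$ of connected diagrams with two legs, each having a trivalent vertex and size at most $Cm$, whose value on every $\g$ is the projection onto the sum of the ideals isomorphic to $\s$.
\end{lemma}
\begin{proof}
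For $2\le k\le15$, let $R_k$ be the partial trace of $\Omega^k$ over the second factor.
It vanishes on $\z$ and acts on a simple ideal $\s'$ by the scalar $\rho_k(\s')=\tr_{\s'\otimes\s'}(\Omega^k)/\dim\s'$.
Note that $\rho_2(\s')\ne0$.
Suppose that $\rho_k(\s)=\rho_k(\s')$ for all these $k$.
By the Vandermonde determinant, the non-zero eigenvalues of $\Omega$ agree for $\s$ and $\s'$, and so do their multiplicities divided by the dimension.
Looking at the least eigenvalue, we see that $\s$ and $\s'$ have the same Coxeter number and the same dimension.
Hence $\s\cong\s'$.

For each of the at most $2m+2$ other types $\s'$ of rank at most $m$, choose $k=k(\s')$ with $\rho_k(\s')\ne\rho_k(\s)$.
Then a suitable multiple of $R_2\prod_{\s'}(R_{k(\s')}-\rho_{k(\s')}(\s'))$ is as required.
\end{proof}

\begin{proposition}\label{P:FFT}
The space $(\g^{\otimes d})^{O(\g)}$ is spanned by the values of diagrams of size at most $C(d+m^2)$.
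\end{proposition}
\begin{proof}
The group $O(\g)$ is generated by $O(\z)$, the groups $\Aut\s_i$ and the permutations of isomorphic ideals.
Hence its invariants are spanned by tensors of the following form.
Some of the $d$ positions are joined in pairs by $\kappa_\z$.
The others are divided into at most $m$ blocks.
Each block is given a type $\s$ and an $\Aut\s$-invariant tensor, and we sum over all assignments of distinct ideals of the given types to the blocks.

We may drop the condition that the ideals be distinct.
Indeed, the additional terms are tensors of the same form with fewer blocks.
We may also replace $\kappa_\z$ by $\kappa_\g$, since the additional terms are invariants with fewer positions in $\z$.
Thus it remains to consider, for a block of $d'$ positions, the sum of an invariant tensor over all ideals of type $\s$.
By Lemma \ref{L:conn}, this tensor is a combination of connected diagrams of size at most $Cd'$ evaluated on $\s$.
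Inserting $\pi_\s$ into one edge of each diagram, and evaluating on $\g$, gives the required sum.
The size for this block is at most $C(d'+m)$, and adding over the blocks proves the assertion.
\end{proof}

\section{Zero modes and sums over lattice vectors}
In this section, we construct the elements of $\cC_g$ that will be used to separate lattices.

\subsection{Weighted graphs}\label{S:graph}
A \emph{weighted graph} $\Gamma$ on $\{1,\dots,r\}$ is a finite sequence of edges $e$, each joining two distinct vertices $i(e)<i'(e)$ and having a weight $t(e)\in\Z_{>0}$.
Multiple edges are allowed.
Let $\#\Gamma$ be the number of edges.
For an edge $e$, define an operator on $V_L^{\otimes r}$ by
$$\Omega_e=\sum_{a\in V_{t(e)}}o(a)_{i(e)}\,o(a^*)_{i'(e)},$$
where the subscripts indicate the tensor factors on which the zero modes act.
For $y\in L^r$, set $e^y=e^{y_1}\otimes\dots\otimes e^{y_r}$.
We define $f_\Gamma(L,y)$ to be the coefficient of $e^y$ in $(\prod_e\Omega_e)e^y$, the product being taken in the given order.
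If $\Gamma$ has no edges, then $f_\Gamma=1$.

\begin{lemma}\label{L:root}
The indicator function of the set of lattices in $\cL_m$ with a given root system belongs to $\cC_g$ for some $g\le Cm^2\log m$.
\end{lemma}
\begin{proof}
The value on $V_1$ of a diagram without legs is a contraction: we use a handle of weight $1$ for each edge and the expression $(x_{(0)}y)_{(1)}z$ for each vertex.
By Lemma \ref{L:proj}, the number $\tr(\pi_\s)/\dim\s$ of ideals of type $\s$ belongs to $\cC_g$ for some $g\le Cm$.
This number is an integer between $0$ and $m/\rank\s$.
By Lagrange interpolation and Lemma \ref{L:con} (1), the indicator function requires genus at most $\sum_\s Cm\cdot m/\rank\s\le Cm^2\log m$.
\end{proof}

\begin{proposition}\label{P:sum}
Let $n_1,\dots,n_r$ be positive integers, and let $P$ be a polynomial of degree at most $D$ in the variables $(y_i|y_{i'})$.
Let $\Gamma_1,\dots,\Gamma_\ell$, $\ell\ge1$, be weighted graphs on $\{1,\dots,r\}$.
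Then the function
$$L\longmapsto\sum_{y\in L^r,\ |y_i|^2=2n_i}P(y)\prod_{j=1}^\ell f_{\Gamma_j}(L,y)$$
belongs to $\cC_g$ for some
$$g\le\sum_{j=1}^\ell\#\Gamma_j+C\Big(D+\ell\sum_{i=1}^rn_i+m^2\log m\Big).$$
\end{proposition}
\begin{proof}
First, we reduce to the case $\ell=1$.
Take $\ell$ tuples $y^{(1)},\dots,y^{(\ell)}$ with the given norms, and let $\Gamma$ be the disjoint union of the $\Gamma_j$.
Then $f_\Gamma=\prod_jf_{\Gamma_j}(L,y^{(j)})$.
The integer $(y_i^{(1)}|y_i^{(j)})$ lies between $-2n_i$ and $2n_i$, and it equals $2n_i$ exactly when the two vectors coincide.
Thus the equality of all the tuples is imposed by a polynomial of degree at most $4\ell\sum_in_i$.

Now let $\ell=1$ and $\Gamma=\Gamma_1$, and set
$$\tilde P(y)=P(y)\prod_{i=1}^r\binom{|y_i|^2/2}{n_i}.$$
Its degree is at most $D+\sum_in_i$.
On tuples with $|y_i|^2\le2n_i$ for all $i$, it equals $P(y)$ if equality holds for all $i$, and it vanishes otherwise.

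Consider a monomial $\prod_{\nu=1}^d(y_{i_{2\nu-1}}|y_{i_{2\nu}})$ of $\tilde P$.
We define a multilinear form $\Phi_L(x_1,\dots,x_{2d})$ on $\g=V_1$ as follows.
Take a handle $(u_i,u_i^*)$ of weight $n_i$ for each vertex $i$, and a handle of weight $t(e)$ for each edge $e$.
Apply to $u_i$ first the operators $(x_\nu)_{(0)}$ with $i_\nu=i$, and then the zero modes prescribed by $\prod_e\Omega_e$.
Call the result $u_i'\in V_{n_i}$.
We let $\Phi_L$ be the sum, over all the handles, of
$$\prod_{i=1}^r(u_i')_{(2n_i-1)}u_i^*\in\C.$$

Set $p=\kappa_\h^{\otimes d}\in\g^{\otimes2d}$, and choose the bases $\{u_i\}$ homogeneous for the momentum.
In $\Phi_L(p)$, the operators $(x_\nu)_{(0)}$ contribute the value of the monomial at the momenta $y_i$ of the $u_i$.
Let $\Psi(L)$ be the combination of these numbers $\Phi_L(p)$ with the coefficients of $\tilde P$.
Only the terms with $u_i=e^{y_i}$ and $|y_i|^2=2n_i$ survive in $\Psi(L)$.
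In such a term, only the $e^{y_i}$-component of $u_i'$ contributes, and $(u_i)_{(2n_i-1)}u_i^*=(-1)^{n_i+1}$ because $u_i$ is primary.
Hence $\Psi$ is the function in the statement, up to a sign independent of $L$.

It remains to show that $L\mapsto\Phi_L(p)$ lies in $\cC_g$.
The form $\Phi_L$ is invariant under the inner automorphism group of $\g$, since the maps $\exp(x_{(0)})$ are automorphisms of $V_L$.
Hence $\Phi_L(p)=\Phi_L(\bar p)$, where $\bar p$ is the canonical projection of $p$ to the invariants of this group.
This projection commutes with $O(\g)$.
By the conjugacy of Cartan subalgebras, $O(\g)$ is generated by the inner automorphisms and the stabilizer of $\h$, and the latter fixes $p$.
Therefore $\bar p$ is invariant under $O(\g)$.

By Proposition \ref{P:FFT}, $\bar p$ is a combination of diagrams of size at most $C(d+m^2)$, and the same combination serves for all lattices with a given root system.
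Evaluating $\Phi_L$ on such a diagram defines a contraction of genus at most $r+\#\Gamma+C(d+m^2)$.
We multiply by the indicator function in Lemma \ref{L:root} and sum over the root systems.
This gives the asserted bound.
\end{proof}

\subsection{Leading terms}
The bound in Proposition \ref{P:sum} does not involve the weights of the edges.
We next show how these weights enter $f_\Gamma$.

\begin{lemma}\label{L:lead}
Let $\Gamma$ be a weighted graph with all weights at most $t$.
Let $K$ be a sublattice of $L$ that contains every vector of $L$ of norm at most $2t$.
For $y\in L^r$, write $y_i=x_i+y_i^\perp$, where $x_i\in\R\otimes_\Z K$ and $y_i^\perp$ is orthogonal to $K$.
Then $f_\Gamma(L,y)$ is the value at $T_{ii'}=(y_i^\perp|y_{i'}^\perp)$ of a polynomial
$$\pm\prod_e\frac{T_{i(e)i'(e)}^{\,t(e)}}{t(e)!}+\Big(\text{terms of degree less than }\sum_et(e)\Big)$$
that depends only on $\Gamma$, $m$ and the isometry class of $(K;x_1,\dots,x_r)$.
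\end{lemma}
\begin{proof}
Let $M^\perp$ be the Heisenberg VOA of the orthogonal complement of $K$ in $\h$, and let $\{h_\alpha\}$ be an orthonormal basis of this complement.
By the assumption on $K$, the spaces $V_{t(e)}$ are contained in the subVOA $V_K\otimes M^\perp$.
The vector $e^{y_i}$ generates the module $V_{x_i+K}\otimes M^\perp(y_i^\perp)$ for this subVOA, where the second factor is the Fock module of momentum $y_i^\perp$.

The tensor $\sum_{a\in V_{t(e)}}a\otimes a^*$ is a linear combination, with universal coefficients, of the tensors
\begin{equation}\label{E:handle}
\prod_{\nu=1}^{s}\Big(\sum_\alpha h_\alpha(-k_\nu)\otimes h_\alpha(-k_\nu)\Big)\sum_{b\in(V_K)_{k_0}}b\otimes b^*,\qquad k_0+k_1+\dots+k_s=t(e),
\end{equation}
where $k_0\ge0$ and $k_1,\dots,k_s\ge1$.
We call each of the $s$ factors in the product a \emph{segment}.
It has one end at $i(e)$ and the other at $i'(e)$.

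Expand the zero modes in terms of modes of $V_K$ and modes $h_\alpha(k)$.
Then $f_\Gamma(L,y)$ becomes a finite sum of products of matrix coefficients in the modules $V_{x_i+K}$ and $M^\perp(y_i^\perp)$.
The factors of the first kind are determined by $(K;x_1,\dots,x_r)$.
We evaluate the factors of the second kind by Wick's theorem.
An end of a segment at the vertex $i$ is either paired with another end at $i$, or it contributes the eigenvalue $(h_\alpha|y_i^\perp)$ of $h_\alpha(0)$.
The pairings join the segments into cycles and paths.
After summation over the indices $\alpha$, a cycle gives the factor $m-\rank K$, and a path from $i$ to $i'$ gives $T_{ii'}$.
We thus obtain a polynomial in the $T_{ii'}$ that depends only on the stated data.

The degree of a term is its number of paths, which is at most $\sum_et(e)$.
Equality holds only if there are no pairings and $s=t(e)$ in \eqref{E:handle} for every $e$.
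In this case $k_0=0$ and $k_1=\dots=k_s=1$, and the coefficient of \eqref{E:handle} is $\pm1/t(e)!$.
This gives the leading term.
\end{proof}

\section{Siegel modular forms on the Jacobian locus}
In this section, we bound the dimension of the space $R_{g,k}$ of restrictions to $\cJ_g$ of the forms in $M_k(\mathrm{Sp}_{2g}(\Z))$.
We begin with a standard estimate by hyperplane sections.

\begin{lemma}\label{L:hilb}
Let $Y$ be a smooth irreducible projective variety of dimension $b\ge1$, and let $\pi:Y\to\PP^b$ be a generically finite morphism of degree $D$.
Set $H=\pi^*\mathcal O(1)$.
If a divisor $A$ satisfies $A\cdot H^{b-1}\le sD$ for an integer $s\ge0$, then $h^0(Y,A)\le D\binom{s+b}{b}$.
\end{lemma}
\begin{proof}
If $b=1$, then $h^0(Y,A)\le sD+1\le D(s+1)$.
Let $b\ge2$.
By Bertini's theorem, the preimage $Y'$ of a general hyperplane is smooth and irreducible.
Since $H$ is nef, $A-(s+1)H$ has no non-zero sections.
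By induction,
$$h^0(Y,A)\le\sum_{j=0}^sh^0(Y',A-jH)\le D\sum_{j=0}^s\binom{s-j+b-1}{b-1}=D\binom{s+b}{b}.\qedhere$$
\end{proof}

We will also use the Arakelov inequality in the following form (\cite{De}).
Consider a family of principally polarized abelian varieties of dimension $g$ over a smooth curve $B^\circ$ with negative Euler characteristic, and assume that it has semistable reduction on the completion of $B^\circ$.
Then the determinant $\lambda$ of the extended Hodge bundle satisfies
\begin{equation}\label{E:Ar}
\deg\lambda\le-\frac g2\,\chi(B^\circ).
\end{equation}

\begin{proposition}\label{P:dim}
For $g\ge3$ and $k\ge1$,
$$\dim R_{g,k}\le\exp\Big(\frac{17}{2}\,g\log g+(3g+1)\log k+Cg\Big).$$
\end{proposition}
\begin{proof}
We may assume that $R_{g,k}\ne0$.
Set $d=\lceil g/2\rceil+1$ and $b=2g+2d-2\le3g+1$.
Let $\mathcal H$ be the Hurwitz space of connected simply branched covers of $\PP^1$ of degree $d$ and genus $g$.
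It is irreducible, carries a universal family, and dominates the moduli space of curves because $2d\ge g+2$.
It is finite and \'etale over the complement $U\subset\PP^b$ of the discriminant, a hypersurface of degree $2b-2$ (see \cite{Fu} and \cite[Chapter XXI]{ACG}).
A fiber consists of conjugacy classes of $b$-tuples of transpositions that generate the symmetric group of degree $d$.
Hence the degree $D$ of $\mathcal H\to U$ satisfies
\begin{equation}\label{E:Hur}
D\le\frac{d^{2b}}{d!}\le\exp\Big(\frac{11}{2}\,g\log g+Cg\Big).
\end{equation}

The space $R_{g,k}$ defines a rational map $\varphi$ from $\mathcal H$ to a projective space.
Choose a smooth projective model $Y$ of $\mathcal H$ on which both $\varphi$ and the map $\pi$ to $\PP^b$ are morphisms.
Set $A=\varphi^*\mathcal O(1)$.
Since $\mathcal H$ dominates the moduli space, $\dim R_{g,k}\le h^0(Y,A)$.

Let $B\subset Y$ be the preimage of a general line.
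It is the completion of an irreducible curve $B^\circ\subset\mathcal H$ with $\chi(B^\circ)=-D(2b-4)$.
Choose a connected finite \'etale cover of $B^\circ$, of degree $\nu$, on which the $3$-torsion of the Jacobian is constant.
The Jacobian then has semistable reduction, and modular forms of weight $k$ extend to sections of $\lambda^k$ on the completed curve (\cite{FC}).
After removing their common zeros, these sections generate the pull-back of $A$.
By \eqref{E:Ar},
$$\nu\,(A\cdot B)\le k\deg\lambda\le\nu Dkg(b-2).$$
Applying Lemma \ref{L:hilb} with $s=kgb$, we obtain
$$\dim R_{g,k}\le D\binom{kgb+b}{b}\le D(6kg)^b.$$
Together with \eqref{E:Hur}, this proves the proposition.
\end{proof}

\section{Linear independence of the partition functions}
In this section, we prove the results stated in the introduction.
Theorem \ref{T:main} is the combination of the following two theorems.

\begin{theorem}\label{T:low}
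If $m$ is sufficiently large, then there is a non-zero relation of genus $\lfloor m^2/81\rfloor$.
\end{theorem}
\begin{proof}
Set $g=\lfloor m^2/81\rfloor$.
By Proposition \ref{P:dim},
$$\log\dim R_{g,m/2}\le\frac{20}{81}\,m^2\log m+Cm^2.$$
Since $20/81<1/4$, Lemma \ref{L:lat} (1) shows that $\dim R_{g,m/2}<|\cL_m|$ for large $m$.
\end{proof}

\begin{theorem}\label{T:up}
There is an absolute constant $C$ such that, for every $m$, there is no non-zero relation of genus $g\ge Cm^2(\log m)^4$.
\end{theorem}
\begin{proof}
Let $S$ be a non-empty subset of $\cL_m$.
We will find $L_0\in S$ and $\Psi\in\cC_g$, with $g\le Cm^2(\log m)^4$, such that $\Psi(L_0)\ne0$ and $\Psi$ vanishes on $S\setminus\{L_0\}$.
By Lemma \ref{L:con}, the set $S$ then cannot be the support of a relation of genus $g$ or more.

Take $L_0$, $b_1,\dots,b_r$ and $n_1,\dots,n_r$ as in Lemma \ref{L:ext}.
Set $N=n_r$, and let $\ell$ be the least positive integer with $2^\ell\ge N$.
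For $0\le j\le\ell$, let $k_j$ be the number of indices $i$ with $n_i\le2^j$.
Set
\begin{align*}
X&=\{(L,y)\mid L\in S,\ y\in L^r,\ |y_i|^2=2n_i\text{ for all }i\},\\
X_j&=\{(L,y)\in X\mid(y_a|y_i)=(b_a|b_i)\text{ for all }a\le k_j\text{ and all }i\}.
\end{align*}
Then $X\supset X_0\supset\dots\supset X_\ell$, and $X_\ell$ consists of the pairs in which $y$ has the Gram matrix of $b_1,\dots,b_r$.
By Lemma \ref{L:ind}, the indicator function of $X_j$ in $X$ is a polynomial $P_j$ in the variables $(y_i|y_{i'})$, $i<i'$, of degree at most
$$D_j=4r\sqrt{Nm\,2^j}.$$

Fix $1\le j\le\ell$, and set $t=2^{j-1}$ and $k=k_{j-1}$.
We claim that there is a linear combination $F_j$ of functions $f_\Gamma$ with
\begin{equation}\label{E:edges}
\#\Gamma\le D_j/t+r^2
\end{equation}
such that $F_j=P_j$ on $X_{j-1}$.
If $k=r$, then $X_j=X_{j-1}$ and we take $F_j=1$.
Assume that $k<r$, and let $(L,y)\in X_{j-1}$.
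Since $n_{k+1}>t$, Lemma \ref{L:ext} (2) shows that $K=\sum_{a\le k}\Z y_a$ contains every vector of $L$ of norm at most $2t$.
Moreover, the isometry class of $(K;x_1,\dots,x_r)$ in Lemma \ref{L:lead} is the same for all pairs in $X_{j-1}$.
In particular, on $X_{j-1}$ the diagonal entries $T_{ii}$ are constant, and each $T_{ii'}$ differs from $(y_i|y_{i'})$ by a constant.
Hence, if all weights of $\Gamma$ are at most $t$, then $f_\Gamma$ agrees on $X_{j-1}$ with a fixed polynomial in the variables $(y_i|y_{i'})$, $i<i'$.
The part of highest degree of this polynomial is a non-zero multiple of
$$\prod_e(y_{i(e)}|y_{i'(e)})^{t(e)}.$$
Every monomial $\prod_{i<i'}(y_i|y_{i'})^{d_{ii'}}$ of degree at most $D_j$ arises in this way: we join $i$ and $i'$ by $\lceil d_{ii'}/t\rceil$ edges whose weights are at most $t$ and add up to $d_{ii'}$.
This graph satisfies \eqref{E:edges}.
The claim follows by induction on the degree.

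Now define
$$\Psi(L)=\sum_{y\in L^r,\ |y_i|^2=2n_i}P_0(y)\prod_{j=1}^\ell F_j(L,y).$$
Let $(L,y)\in X$.
If $(L,y)\in X_\ell$, then the summand is $1$.
Otherwise, let $j$ be the least index with $(L,y)\notin X_j$.
Then the summand is $0$, because $P_0(y)=0$ if $j=0$, and $F_j(L,y)=P_j(y)=0$ if $j\ge1$.
Since the $b_i$ generate the unimodular lattice $L_0$, we conclude that $\Psi(L_0)=|O(L_0)|$ and that $\Psi$ vanishes on $S\setminus\{L_0\}$.

Finally, we expand the product and apply Proposition \ref{P:sum} to each term.
It follows that $\Psi\in\cC_g$ for some
\begin{align*}
g&\le\sum_{j=1}^\ell\Big(\frac{D_j}{2^{j-1}}+r^2\Big)+C\big(D_0+\ell rN+m^2\log m\big)\\
&\le C\big(r\sqrt{Nm}+\ell r^2+\ell rN+m^2\log m\big).
\end{align*}
By Lemma \ref{L:ext} (1), we have $r\le Cm\log m$, $N\le Cm(\log m)^2$ and $\ell\le C\log m$.
Therefore $g\le Cm^2(\log m)^4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
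Let $g$ be large, and let $m$ be the least multiple of $8$ with $m\ge9\sqrt g$.
By Theorem \ref{T:low}, there is a non-zero relation $(c_L)$ of genus $g$.
Since $g\ge m$, the form $\sum_Lc_L\Theta_L^{(g)}$ is non-zero on $\HH_g$.
Its weight is $m/2\le\frac92\sqrt g+4\le5\sqrt g$.

Set $k=w(g)$.
By the first part, $0<k<g/2$.
By Theorem \ref{T:sing}, a non-zero form of weight $k$ vanishing on $\cJ_g$ gives a non-zero relation of genus $g$ for $m=2k$.
Theorem \ref{T:up} now yields $g\le Ck^2(\log g)^4$, which is the lower bound.
\end{proof}

\begin{remark}
The proof of Theorem \ref{T:up} does not use the theorem of \cite{CS}, so it also gives another proof that no relation holds in all genera.
Theorem \ref{T:low} shows in particular that the partition functions of all holomorphic VOAs of large central charge $m$ are linearly dependent in every genus up to $m^2/81$.
Our upper bound applies only to lattice VOAs.
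\end{remark}

\begin{remark}\label{R:log}
The factor $(\log m)^4$ comes from the term $\ell rN$.
The number of stages and the number of generators contribute one logarithm each, and the covering radius bound contributes two.
It remains open whether $\gamma(m)=O(m^2)$, or equivalently, whether $w(g)$ is bounded below by a positive multiple of $\sqrt g$.
\end{remark}

\begin{thebibliography}{ACG}

\bibitem[ACG]{ACG} E. Arbarello, M. Cornalba and P.\,A. Griffiths, \emph{Geometry of algebraic curves, Volume II}, Grundlehren Math. Wiss. \textbf{268}, Springer, 2011.

\bibitem[BN]{BN} D. Bar-Natan, On the Vassiliev knot invariants, \emph{Topology} \textbf{34} (1995), 423--472.

\bibitem[CC]{CC} S. Carpi and G. Codogni, Vertex operator algebras, partition functions and Teichm\"uller modular forms, arXiv:2605.26972.

\bibitem[CS]{CS} G. Codogni and N.\,I. Shepherd-Barron, The non-existence of stable Schottky forms, \emph{Compos. Math.} \textbf{150} (2014), 679--690.

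\bibitem[De]{De} P. Deligne, Un th\'eor\`eme de finitude pour la monodromie, in \emph{Discrete groups in geometry and analysis}, Progr. Math. \textbf{67}, Birkh\"auser, 1987, 1--19.

\bibitem[FC]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[FGS]{FGS} H. Farkas, S. Grushevsky and R. Salvati Manni, An explicit solution to the weak Schottky problem, \emph{Algebr. Geom.} \textbf{8} (2021), 358--373.

\bibitem[Fr]{Fr} E. Freitag, \emph{Siegelsche Modulfunktionen}, Grundlehren Math. Wiss. \textbf{254}, Springer, 1983.

\bibitem[FLM]{FLM} I. Frenkel, J. Lepowsky and A. Meurman, \emph{Vertex operator algebras and the Monster}, Academic Press, 1988.

\bibitem[Fu]{Fu} W. Fulton, Hurwitz schemes and irreducibility of moduli of algebraic curves, \emph{Ann. of Math.} \textbf{90} (1969), 542--575.

\bibitem[GV]{GV} M.\,R. Gaberdiel and R. Volpato, Higher genus partition functions of meromorphic conformal field theories, \emph{J. High Energy Phys.} \textbf{06} (2009), 048.

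\bibitem[vG]{vG} B. van Geemen, Siegel modular forms vanishing on the moduli space of curves, \emph{Invent. Math.} \textbf{78} (1984), 329--349.

\bibitem[GS]{GS} S. Grushevsky and R. Salvati Manni, The superstring cosmological constant and the Schottky form in genus 5, \emph{Amer. J. Math.} \textbf{133} (2011), 1007--1027.

\bibitem[Ig]{Ig} J. Igusa, Schottky's invariant and quadratic forms, in \emph{E.\,B. Christoffel}, Birkh\"auser, 1981, 352--362.

\bibitem[LM]{LM} R. Lazarsfeld and M. Musta\c{t}\u{a}, Convex bodies associated to linear series, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{42} (2009), 783--835.

\bibitem[Mu]{Mu} M.\,K.-H. M\"uller, Linear independence of theta series of positive-definite even unimodular lattices, arXiv:2602.14746.

\bibitem[Pr]{Pr} C. Procesi, The invariant theory of $n\times n$ matrices, \emph{Adv. Math.} \textbf{19} (1976), 306--381.

\bibitem[RS]{RS} O. Regev and N. Stephens-Davidowitz, A reverse Minkowski theorem, \emph{Ann. of Math.} \textbf{199} (2024), 1--49.

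\bibitem[Sc]{Sc} A. Schrijver, Tensor subalgebras and first fundamental theorems in invariant theory, \emph{J. Algebra} \textbf{319} (2008), 1305--1319.

\bibitem[Se]{Se} J.-P. Serre, \emph{A course in arithmetic}, Grad. Texts in Math. \textbf{7}, Springer, 1973.

\bibitem[Tu]{Tu} M.\,P. Tuite, The Heisenberg generalized vertex operator algebra on genus $g$ Riemann surfaces, Contemp. Math. \textbf{768}, Amer. Math. Soc., 2021.

\bibitem[TW]{TW} M.\,P. Tuite and M. Welby, General genus Zhu recursion for vertex operator algebras, arXiv:1911.06596.

\bibitem[We]{We} H. Weyl, \emph{The classical groups}, Princeton University Press, 1939.

\end{thebibliography}

\end{document}
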